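# A $2^{3n/4}$ lower bound for online Ramsey numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the diagonal online Ramsey number satisfies $\tilde r(n,n)\ge 2^{(3/4-o(1))n}$. This improves the bound $2^{(2-\sqrt2)n-O(1)}$ of Conlon, Fox, Grinshpun and He. We also prove their conjecture that a Painter who colours edges independently survives for $2^{(2/3+o(1))n}$ moves, so an adaptive Painter does exponentially better. The same argument determines, asymptotically, the largest clique that adaptive edge queries can find in a dense random graph. Finally, for fixed $m$ we determine $\tilde r(m,n)$ up to a polylogarithmic factor.

## 1. Introduction

In the online Ramsey game of Beck [3] and Kurek and Ruciński [12], Builder draws edges one at a time on an infinite vertex set, and Painter immediately colours each edge red or blue. The number $\tilde r(m,n)$ is the least number of moves in which Builder can force a red $K_m$ or a blue $K_n$. It satisfies $\tilde r(m,n)\ge r(m,n)/2$, where $r(m,n)$ is the usual Ramsey number.

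### The diagonal case

Conlon, Fox, Grinshpun and He [5] proved that
$$\tilde r(n,n)\ge 2^{(2-\sqrt2)n-O(1)},\qquad 2-\sqrt2=0.585\ldots$$
To my knowledge this is the best previous bound. Our main result raises the base of the exponential from $1.500\ldots$ to $1.681\ldots$.

**Theorem 1.** $\tilde r(n,n)\ge 2^{(3/4-o(1))n}$.

### The random Painter

The Painter of [5] colours each edge red independently with a fixed probability $p$. Let $\tilde r_{\rm rand}(n,n)$ be the number of moves Builder needs to win with probability at least $1/2$ against the best such Painter. Conjecture 7(a) of [5] states that $\tilde r_{\rm rand}(n,n)=2^{(2/3+o(1))n}$.

Feige, Gamarnik, Neeman, Rácz and Tetali [8] asked a related question: how large a clique can be found in $G(M,1/2)$ with $M^\delta$ adaptive edge queries? A simple algorithm finds one of size $(1+\delta/2-o(1))\log_2M$. The best upper bound on the leading constant was $1+\sqrt{1-(2-\delta)^2/2}$, due to Alweiss, Ben Hamida, He and Moreira [2]. Better bounds were known for boundedly many rounds of queries [6, 7]. We settle the fully adaptive problem and the conjecture.

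**Theorem 2.** Fix $p\in(0,1)$, $\delta\in[1,2]$ and $\varepsilon>0$. An algorithm making at most $M^\delta$ adaptive edge queries to $G(M,p)$ outputs a clique of size at least $(1+\delta/2+\varepsilon)\log_{1/p}M$ with probability $o(1)$. Consequently,
$$\tilde r_{\rm rand}(n,n)=2^{(2/3+o(1))n}.$$

### The off-diagonal case

For fixed $m$, it was shown in [5] that $\tilde r(m,n)=O(n^m)$, and that this is tight up to logarithmic factors when $m=3$. Guo and Warnke [9] proved $\tilde r(m,n)\ge n^{(m+3)/2-o(1)}$. Bradač's recent bound on $r(m,n)$ [4] gives $\tilde r(m,n)\ge n^{m-1-o(1)}$. A short reduction gains the missing factor of $n$.

**Theorem 3.** For $m,n\ge3$ and $R=r(m,n)-1$,
$$\tilde r(m,n)\ge \frac R4\left\lfloor\frac{R}{2r(m-1,n)}\right\rfloor .$$
Hence $\tilde r(m,n)=\Omega_m\big(n^m/(\log n)^{3m-5}\big)$, and $\tilde r(m,n)=n^{m-o(1)}$ for every fixed $m\ge3$.

### Method

Against a random Painter, Builder's natural strategy is to fix a red clique $S$ and then build many edges inside its common red neighbourhood. Proposition 4 shows that some such configuration is necessary, even when Painter chooses the colour probabilities adaptively. Theorem 2 follows quickly. For Theorem 1, Painter detects these configurations by multiplicative weights, in the spirit of [13], and biases their edges towards the other colour.

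Lemma 5 uses the deletion method of Rödl and Ruciński [16] (see also [10]). Lemma 6 is related to spread approximations [11] and to correlation rounding [15]. Martingale weights and the activation of vertices by degree both appear in [5].

Logarithms are base 2 unless indicated, and $x_+=\max(x,0)$. We take $n$ large, and "whp" means with probability $1-o(1)$.

## 2. A criterion for randomised Painters

Consider a game of at most $N$ moves on a finite vertex set $V$, against a deterministic Builder. Give each pair $e$ of vertices an independent uniform variable $\xi_e\in[0,1]$. When $e$ is built, Painter computes a number $p_e$ from $e$ and the *history*, meaning the sequence of earlier edges and their colours. Painter colours $e$ red if and only if $\xi_e\le p_e$. Given the history up to any time, the variables of the unbuilt pairs are uniform, mutually independent, and independent of the other variables.

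Put $\Delta=\lceil n^{0.9}\rceil$. For $S\subseteq V$, let $\Gamma_t(S)$ be the set of vertices $x\notin S$ which, after $t$ moves, have no blue edge to $S$ and at least $|S|-\Delta$ red edges to $S$. Let $Q_t(W)$ be the set of edges built inside $W$ in the first $t$ moves. Degrees and neighbourhoods refer to built edges of either colour.

**Proposition 4.** Fix $q,\eta,\gamma\in(0,1)$. Suppose that $|V|\le q^{-(1-\eta)n}$ and that always $p_e\le q$. Call a triple $(t,S,W)$ *heavy* if
$$|S|\le(1-\eta/2)n,\qquad W\subseteq\Gamma_t(S),\qquad |W|\le\sqrt{2N},\tag{1}$$
and
$$\sum_{e\in Q_t(W)}p_e^{\,n-|S|}>2^{-\gamma n}.$$
Then the probability that a red $K_n$ is created and no triple is heavy is $o(1)$, uniformly over both players' strategies.

Throughout this section $|V|\le2^{O(n)}$, and implicit constants may depend on $q,\eta,\gamma$.

### 2.1 Two lemmas

Let $P=\{0,1/n,2/n,\dots,1\}$.

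**Lemma 5.** Whp the following holds. Let $k\le n$, let $A_1,\dots,A_k\subseteq V$ be disjoint and nonempty, and let $p_{ij}\in P$ for $i<j$. Then there are sets $E_{ij}\subseteq A_i\times A_j$ with $|E_{ij}|\le n^4\max(|A_i|,|A_j|)$ such that
$$\sum_{x\in A_1\times\dots\times A_k}\ \prod_{i<j}\Big(\tfrac1n+\mathbf 1\big[\xi_{x_ix_j}\le p_{ij},\ (x_i,x_j)\notin E_{ij}\big]\Big)\le 2^k\prod_i|A_i|\prod_{i<j}\big(p_{ij}+\tfrac1n\big).\tag{2}$$

*Proof.* We first recall the deletion inequality. Let $Y$ be a multilinear polynomial of degree at most $n$, with nonnegative coefficients, in independent $0/1$ variables. Suppose $\mathbb EY>0$, and let $g\ge1$ be an integer. Then, with probability at least $1-2^{-g}$, we can set at most $gn$ variables to zero so that the value of $Y$ becomes at most $2\mathbb EY$.

To see this, let $Y_g$ be the sum of the products of all ordered $g$-tuples of terms of $Y$ with pairwise disjoint sets of variables. Independence gives $\mathbb EY_g\le(\mathbb EY)^g$. If no suitable deletion exists, choosing the terms one at a time gives $Y_g\ge(2\mathbb EY)^g$. Now apply Markov's inequality.

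By relabelling, assume $|A_1|\le\dots\le|A_k|$. We define the sets $E_{ij}$ by recursion on $k$. They will depend only on the data $(A_i),(p_{ij})$ and on the variables $\xi_e$ inside $A_1\cup\dots\cup A_k$. The case $k=1$ is trivial.

For $k\ge2$, condition on the variables inside $A_1\cup\dots\cup A_{k-1}$, and keep the sets $E_{ij}$, $j<k$, already defined for the truncated data. Let $Z$ be the left side of (2) for the truncated data. With every $E_{ik}$ empty, the left side of (2) is a polynomial $Y$ as above in the indicators $\mathbf 1[\xi_{xy}\le p_{ik}]$, where $(x,y)\in A_i\times A_k$ and $i<k$. Its conditional mean is
$$Z\,|A_k|\prod_{i<k}(p_{ik}+1/n).$$
Apply the deletion inequality with $g=n^3|A_k|$. Let the sets $E_{ik}$ record the first suitable deletion in a fixed order. If there is none, take them empty and say that this step fails.

There are at most $n(|V|+1)^{an}(n+1)^{n^2}=2^{O(an^2\log n)}$ choices of data whose largest set has size $a$. For each, the last step fails with probability at most $2^{-an^3}$. Summing over $a\ge1$ shows that whp no step fails. Then (2) follows by induction on $k$. ∎

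The next lemma is deterministic.

**Lemma 6.** Let $\mathcal F$ be a nonempty family of $\ell$-subsets of $V$, where $\ell\le n$. There is a set $\mathcal G$ of $\ell$-tuples, each an ordering of a member of $\mathcal F$, whose coordinate projections $A_1,\dots,A_\ell$ are pairwise disjoint, and such that:

1. $|\mathcal G|\ge2^{-O(n^{7/4})}|\mathcal F|$.
2. For each $i$, either $|A_i|=1$ or $|A_i|\ge2^{n^{3/4}}$.
3. For any sets $E_{ij}\subseteq A_i\times A_j$ ($i<j$) of density at most $2^{-3\sqrt n}$, some $x\in\mathcal G$ has $(x_i,x_j)\in E_{ij}$ for only $O(n^{7/4})$ pairs $i<j$.

*Proof.* A random partition of $V$ into $\ell$ labelled parts makes a given $\ell$-set a transversal with probability $\ell!/\ell^\ell\ge e^{-n}$. So there is a set $\mathcal G_0$ of at least $e^{-n}|\mathcal F|$ orderings of members of $\mathcal F$ with pairwise disjoint projections. Choose a nonempty $\mathcal G\subseteq\mathcal G_0$ maximising
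$$\Phi(\mathcal G)=n^{1/4}\log|\mathcal G|-\sum_{i}\Big(\log|A_i|+n\cdot\mathbf 1[|A_i|>1]\Big),$$
where the $A_i$ are the projections of $\mathcal G$.

The subtracted sum always lies between $0$ and $O(n^2)$. Thus $\Phi(\mathcal G)\ge\Phi(\mathcal G_0)$ gives property 1.

If $|A_i|>1$, restrict $\mathcal G$ to the most popular value of coordinate $i$. The first term of $\Phi$ falls by at most $n^{1/4}\log|A_i|$, and the subtracted sum falls by at least $n$. Maximality gives property 2.

For property 3, let $F_{ij}(y)=\{v\in A_i:(v,y)\in E_{ij}\}$ for $y\in A_j$. Let $H_j$ be the set of $y\in A_j$ with $|F_{ij}(y)|>2^{-\sqrt n}|A_i|$ for some $i<j$. Then
$$|H_j|\le n2^{-2\sqrt n}|A_j|\le2^{-\sqrt n}|A_j|.$$
Put $h=\lceil Cn^{3/4}\rceil$ for a large constant $C$. Suppose that every $x\in\mathcal G$ has more than $2hn$ pairs in the sets $E_{ij}$. Then every $x\in\mathcal G$ satisfies one of the following alternatives:

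- $x_j\in H_j$ for at least $h$ indices $j$;
- for some $j$ with $x_j\notin H_j$, we have $x_i\in F_{ij}(x_j)$ for at least $h$ indices $i$.

Classify the tuples by the alternative, by the set of indices, and in the second case also by $j$ and $x_j$. There are $2^{O(n)}$ classes. In each class, at least $h$ projections shrink by a factor of at least $2^{\sqrt n}$. Passing to the largest class therefore increases $\Phi$ by at least $h\sqrt n-O(n^{5/4})$. This is positive for large $C$, a contradiction. ∎

### 2.2 Proof of Proposition 4

Put
$$\ell=n-3\Delta-1,\qquad \ell_1=\lceil(1-\eta/2)n\rceil,\qquad \ell_0=\lceil(1-\eta)n\rceil.$$

At time $t$, a *container* is either the set of all vertices of degree at least $\sqrt{2N}$, or the neighbourhood of one vertex of smaller degree. There are at most $|V|+1$ containers, each of size at most $\sqrt{2N}$.

A *near-clique* at time $t$ is an $\ell$-subset of a container which spans no blue edge, and within which each vertex lies in at most $\Delta$ unbuilt pairs.

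Let $\mathcal L_t$ be a smallest family of $\ell_1$-sets such that every near-clique at time $t$ contains a member of $\mathcal L_t$. Break ties by a fixed rule, so that $\mathcal L_t$ is determined by the history up to time $t$.

**Step 1. If the conclusion of Lemma 5 holds and no triple is heavy, then $|\mathcal L_t|\le2^{O(n^{7/4})}$ for all $t$.**

Let $\mathcal F$ be any nonempty family of near-cliques at time $t$. It suffices to find an $\ell_1$-set contained in a $2^{-O(n^{7/4})}$ fraction of the members of $\mathcal F$. Indeed, there are at most $2^{O(n^2)}$ near-cliques, so choosing such sets greedily covers them all in $2^{O(n^{7/4})}$ steps.

At the cost of a factor $|V|+1$, assume that all members of $\mathcal F$ lie in one container. Apply Lemma 6. Let $S$ be the union of the singleton sets $A_i$, and let $W$ be the union of the others. Every tuple in $\mathcal G$ contains $S$, and distinct tuples give distinct sets. If $|S|\ge\ell_1$, we are done by property 1.

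Suppose instead that $|S|<\ell_1$. We show that $(t,S,W)$ is heavy, a contradiction. The set $W$ lies in the container, and each vertex of $W$ lies in a near-clique together with $S$. Hence (1) holds.

Relabel the non-singleton sets as $A_1,\dots,A_k$, where $k=\ell-|S|\ge\eta n/3$. For this step, set $p_e=0$ for pairs unbuilt at time $t$. For $i<j\le k$, let $p_{ij}$ be the largest $p\in P$ such that at least a $2^{-4\sqrt n}$ fraction of the pairs $e\in A_i\times A_j$ satisfy $p_e>p-1/n$. By maximality, less than a $2^{-4\sqrt n}$ fraction satisfy $p_e>p_{ij}$.

Take the sets $E_{ij}$ from Lemma 5. By property 2, their densities are at most $n^42^{-n^{3/4}}$. Let $E'_{ij}$ consist of $E_{ij}$ together with the pairs in $A_i\times A_j$ satisfying $p_e>p_{ij}$. Its density is at most $2^{-3\sqrt n}$.

By property 3, some $x\in\mathcal G$ has only $O(n^{7/4})$ pairs in the sets $E'_{ij}$. At most $n\Delta$ of its pairs are unbuilt. Every remaining pair $e=x_ix_j$ with $i<j\le k$ is red, so it satisfies $\xi_e\le p_e\le p_{ij}$, and it lies outside $E_{ij}$. Thus $(x_1,\dots,x_k)$ contributes at least $n^{-O(n^{1.9})}=2^{-o(n^2)}$ to the left side of (2). Raising (2) to the power $k-1$ gives
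$$\prod_{i<j\le k}\Big(|A_i||A_j|\,(p_{ij}+1/n)^{k-1}\Big)\ge2^{-o(n^3)}.$$
There are $\Omega(n^2)$ factors, so some pair $i<j$ satisfies
$$|A_i||A_j|\,(p_{ij}+1/n)^{k-1}\ge2^{-o(n)}.$$
Since $|V|\le2^{O(n)}$ and $k=\Omega(n)$, this $p_{ij}$ is bounded below by a positive constant. Also $n-|S|=k+o(n)$. Therefore
$$\sum_{e\in Q_t(W)}p_e^{\,n-|S|}\ge2^{-4\sqrt n}|A_i||A_j|\,(p_{ij}-1/n)^{n-|S|}\ge2^{-o(n)}.$$
So the triple is heavy, which completes Step 1.

**Step 2. The probability that a red $K_n$ is created and every $\mathcal L_t$ obeys the bound of Step 1 is $o(1)$.**

For an $\ell_0$-set $T$, let
$$C(T)=\{x\notin T:\ \xi_{xy}\le q\text{ for all }y\in T\}.$$
Since $|V|q^{\ell_0}\le1$, we have $\Pr(|C(T)|\ge n^2)\le1/(n^2)!$. There are $2^{O(n^2)}$ sets $T$, so whp $|C(T)|\le n^2$ for all of them.

Call $(t,T)$ *lucky* if $|C(T)|\le n^2$ and some $(n-\ell_0)$-subset of $C(T)$ has at least $\eta^2\Delta^2/5$ unbuilt pairs at time $t$, with $\xi_e\le q$ for all its unbuilt pairs. Condition on the history up to time $t$ and on the variables of all pairs meeting $T$. This determines $C(T)$ and leaves the variables of the unbuilt pairs inside $C(T)$ independent and uniform. So, given the history up to time $t$, each $(t,T)$ is lucky with probability at most $n^{2n}q^{\eta^2\Delta^2/5}$.

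Now take a union bound over the times $t$ at which $\mathcal L_t$ obeys the bound of Step 1, and over the $\ell_0$-subsets $T$ of members of $\mathcal L_t$. This is legitimate because $\mathcal L_t$ is determined by the history up to time $t$. The probability that any such $(t,T)$ is lucky is at most
$$|V|^2\cdot2^{O(n^{7/4})}\cdot2^n\cdot n^{2n}q^{\eta^2\Delta^2/5}=o(1),$$
since $\Delta^2\ge n^{1.8}$.

It remains to find such a lucky pair when a red $n$-clique $K$ is created and all $|C(T)|\le n^2$. Choose $t$ at which exactly $\Delta^2$ pairs of $K$ are unbuilt. Delete from $K$ the at most $2\Delta$ vertices lying in more than $\Delta$ of these pairs. If some remaining vertex has degree less than $\sqrt{2N}$, keep only its neighbours, losing at most $\Delta+1$ further vertices. In either case the remaining set lies in a container. Thus $K$ contains a near-clique at time $t$, and hence some $S\in\mathcal L_t$.

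A uniformly random $\ell_0$-subset of $S$ is disjoint from any given pair with probability at least
$$\frac{(\ell_1-\ell_0)(\ell_1-\ell_0-1)}{\ell_1(\ell_1-1)}\ge\frac{\eta^2}5.$$
So for some such subset $T$, the set $K\setminus T$ has at least $\eta^2\Delta^2/5$ unbuilt pairs at time $t$. Every pair of $K$ is eventually red and therefore has $\xi_e\le q$. Hence $K\setminus T\subseteq C(T)$, and $(t,T)$ is lucky.

Lemma 5 and the two steps prove the proposition. ∎

## 3. Concentration, and the proof of Theorem 2

We need a tail bound that allows adaptive choices. From now on $0<p_e<1$.

Suppose that $L$ gamblers watch the game. Just before an edge is coloured, at most one of them predicts its colour. The choice of gambler and prediction may depend on the edge and the history. Fix $\rho\in(0,1]$. A gambler *wins* if, at some moment, all his predictions so far have been right and the product of their conditional probabilities is at most $\rho$.

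**Lemma 7.** With probability at least $1-e^{-n^3}$, at most $8L\rho+n^3$ gamblers win.

*Proof.* Give each gambler fortune $1$. A right prediction of conditional probability $\theta$ divides his fortune by $\theta$, and a wrong prediction sets it to zero. Freeze his fortune when he wins.

The product of the fortunes of any $g$ gamblers is a nonnegative martingale. So these $g$ gamblers all win with probability at most $\rho^g$. For $g=\lfloor8L\rho+n^3\rfloor+1$, we have $\binom Lg\rho^g\le(eL\rho/g)^g\le e^{-g}$. ∎

*Proof of Theorem 2.* By conditioning on its random choices, assume the algorithm is deterministic. Put $n=\lceil(1+\delta/2+\varepsilon)\log_{1/p}M\rceil$. Let the algorithm also query all pairs among $n$ of its output vertices, so that it makes at most $N=\lfloor2M^\delta\rfloor$ queries in total. Regard edges as red and non-edges as blue. Proposition 4 applies with $p_e=q=p$ and $\eta=1/3$.

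For a set $S$ of size at most $n$, let a gambler at each $x\notin S$ predict red on the first $(|S|-\Delta)_+$ queries between $x$ and $S$. By Lemma 7 and a union bound over $S$, whp
$$|\Gamma_t(S)|\le8Mp^{|S|-\Delta}+n^3$$
for all such $S$ and all $t$.

If $(t,S,W)$ satisfies (1), then either $|W|\le2n^3$ or $|W|^2\le\sqrt{2N}\cdot16Mp^{|S|-\Delta}$. Since $|S|\le5n/6$, it follows that
$$|W|^2p^{\,n-|S|}\le4n^6p^{n/6}+32M^{1+\delta/2}p^{\,n-\Delta}=2^{-\Omega(n)}.$$
So for a small constant $\gamma$, whp no triple is heavy. Proposition 4 gives the first assertion.

A game of $N$ moves touches at most $2N$ vertices. Naming them in order of appearance, we may play it on a fixed set of $2N$ vertices. Applying the first assertion to both colours, with $M=2N$, $p=1/2$ and $\delta=1$, gives $\tilde r_{\rm rand}(n,n)\ge2^{(2/3-o(1))n}$.

The matching upper bound is the known strategy of [5, 8]. Builder plays for the more likely colour. Starting from $M$ vertices, he repeatedly passes to the neighbourhood of a vertex in that colour, for $\lfloor\frac12\log M\rfloor$ steps. He then builds all pairs among $\Theta(\sqrt M)$ of the remaining vertices. Whp this gives a clique of size $(3/2-o(1))\log M$ in $O(M\log M)$ moves. ∎

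## 4. An adaptive Painter: proof of Theorem 1

Fix $\varepsilon\in(0,1/20)$ and put
$$d=\Big\lfloor\frac n{8/3+\varepsilon}\Big\rfloor,\qquad D=2^d,\qquad N=D^2/2,\qquad |V|=D^2.$$
We give a randomised Painter who, against any fixed Builder strategy, whp creates no monochromatic $K_n$ in $N$ moves. Then no Builder strategy guarantees a win in $N$ moves. Letting $\varepsilon\to0$ proves Theorem 1.

Let $J=\lceil3/\varepsilon\rceil$. For $0\le j\le J$, define $z_j,\mu_j,\lambda_j$ by
$$z_j=\frac23+\frac j{3J},\qquad \mu_j=\frac{2z_j}{z_j+2/3},\qquad 2^{-\lambda_j}+2^{-\mu_j}=1.$$
Then $\mu_j$ increases from $1$ to $6/5$, and $\lambda_j$ decreases from $1$. The AM–GM inequality gives $\lambda_j+\mu_j\ge2$. Thus $\lambda_j\ge4/5$, and $1-\lambda_j\le\mu_j-1\le\frac34(z_j-\frac23)$. The latter rearranges to
$$2-2z_j\le\tfrac83\lambda_j-2.\tag{3}$$

### 4.1 The strategy

Each vertex has a *level* in $\{0,\dots,J\}$ and is either *settled* or *unsettled*. Initially all vertices are unsettled and have level $0$. A vertex of positive level *avoids* one colour, which is fixed when it leaves level $0$. Both colours are *eligible* for a vertex of level $0$. For any other vertex, only the colour it avoids is eligible.

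**Colouring rule.** Suppose both ends of the new edge avoid the same colour $c$, and let $j$ be the smaller of their levels. Then the edge receives colour $c$ with probability $2^{-\mu_j}$. Every other edge is coloured by a fair coin.

To update the levels, let $\mathcal T$ be the family of subsets of $V$ of size at most $d$. For $T\in\mathcal T$, a vertex $x$ and a colour $c$, define the current weight
$$w^c(T,x)=2^{b-d}$$
if $x\notin T$, exactly $b$ edges have been built between $x$ and $T$, and all of them have colour $c$. If $x\in T$, or one of these edges has the other colour, put $w^c(T,x)=0$. All weights lie in $[0,1]$.

For each colour $c$ and each $j<J$, Painter maintains masses $\pi_j^c(T)$, initially equal to $1/|\mathcal T|$.

**Update rule.** After each move, repeat the following while some unsettled vertex $x$ has level $j<J$ and degree at least $D^{z_j}$. Take the first such $x$ in a fixed order. For each eligible colour $c$, compute
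$$\sigma^c=\sum_{T\in\mathcal T}\pi_j^c(T)\,w^c(T,x).$$

- If $\sigma^c>D^{2z_j-2}$ for an eligible $c$, then $x$ is *promoted* to level $j+1$ and avoids $c$. If both colours qualify, choose red.
- Otherwise $x$ settles, and stays at level $j$ for ever. For each eligible $c$ and each $T\in\mathcal T$, multiply $\pi_j^c(T)$ by $1+D^{-z_j}w^c(T,x)$.

The resulting probabilities depend only on the new edge and the history, as Section 2 requires. Each colour always has probability at most $2^{-4/5}$.

**Lemma 8.** For each $c$ and $j<J$, we always have $\sum_T\pi_j^c(T)\le2$. Moreover, for each $T\in\mathcal T$,
$$\sum_xw^c(T,x)\le3d^2D^{z_j}.\tag{4}$$
Here $x$ ranges over the vertices that settle at level $j$ with $c$ eligible, and each weight is evaluated when $x$ settles.

*Proof.* Each such vertex increases the total mass by $D^{-z_j}\sigma^c\le D^{z_j-2}$. At most $D^{2-z_j}$ vertices ever reach degree $D^{z_j}$. So the total mass stays at most $2$.

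In particular, $\prod_x(1+D^{-z_j}w^c(T,x))\le2|\mathcal T|\le2^{3d^2}$. Since $1+y\ge2^y$ on $[0,1]$, we obtain (4). ∎

### 4.2 Common neighbourhoods

We analyse red cliques. The argument never uses how ties are broken, so it applies equally to blue cliques, with $1-\xi_e$ in place of $\xi_e$.

At time $t$, after the updates, define the following sets.

- $U$ is the set of vertices that do not avoid blue. Every edge built so far at such a vertex had $p_e\le1/2$.
- For $0\le j<J$, $U_j$ is the set of vertices of $U$ that have settled at level $j$.
- For $1\le j\le J$, $B_j$ is the set of vertices of level $j$ that avoid blue. Every edge built so far at such a vertex had $1/2\le p_e\le2^{-\lambda_j}$.

The sets $U,B_1,\dots,B_J$ partition $V$.

**Lemma 9.** Whp the following bounds hold uniformly for all $t$, all $j$ in the ranges above, and all $S$ with $|S|\le n$. Write $s=|S|/d$ and $\Gamma=\Gamma_t(S)$. Then
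$$\begin{aligned}
\text{(a)}\quad&|\Gamma\cap U|\le D^{(2-s)_++o(1)},\\
\text{(b)}\quad&|\Gamma\cap B_j|\le D^{(2-s\lambda_j)_++o(1)},\\
\text{(c)}\quad&|\Gamma\cap B_j|\le D^{2-2z_{j-1}+(1-s\lambda_j)_++o(1)},\\
\text{(d)}\quad&|\Gamma\cap U_j|\le D^{z_j+(1-s)_++o(1)}.
\end{aligned}$$

*Proof.* We apply Lemma 7 only $2^{O(n^2)}$ times, so whp all applications succeed. Put $a=(|S|-\Delta)_+=sd-o(d)$.

For $T\in\mathcal T$, $0\le b\le d$ and $0\le j\le J$, let $X(S,T,b,j)$ be the set of $x\notin S\cup T$ for which both of the following hold at the end of the game:

- the first $a$ edges between $x$ and $S$ exist, are red, and had $p_e\le2^{-\lambda_j}$;
- the first $b$ edges between $x$ and $T$ exist, are blue, and had $p_e\ge1/2$.

Let a gambler at each $x\notin S\cup T$ predict these colours. He quits if some edge is required to have both colours, since then $x\notin X(S,T,b,j)$. Different gamblers use different edges. Lemma 7 gives
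$$|X(S,T,b,j)|\le8D^2\,2^{-a\lambda_j-b}+n^3.\tag{5}$$
We have $\Gamma\cap U\subseteq X(S,\emptyset,0,0)$ and $\Gamma\cap B_j\subseteq X(S,\emptyset,0,j)$. This proves (a) and (b).

For (c), let $w_x(T)$ be the value of $w^{\rm blue}(T,x)$ when $x\in B_j$ was promoted to level $j$. If $x\in\Gamma\cap B_j$ and $w_x(T)=2^{b-d}$, then $x\in X(S,T,b,j)$. By (5), every $T\in\mathcal T$ satisfies
$$\sum_{x\in\Gamma\cap B_j}w_x(T)\le(d+1)\big(8D\,2^{-a\lambda_j}+n^3\big)\le D^{(1-s\lambda_j)_++o(1)}.$$
Let $\pi$ be the final value of $\pi_{j-1}^{\rm blue}$. Masses never decrease, so the promotion rule gives
$$\sum_T\pi(T)w_x(T)>D^{2z_{j-1}-2}\qquad\text{for every }x\in B_j.$$
Sum this over $x\in\Gamma\cap B_j$ and use $\sum_T\pi(T)\le2$. This proves (c).

For (d), note that $\Gamma_t(S)\subseteq\Gamma_t(S')$ whenever $S'\subseteq S$. So we may assume $|S|\le d$.

Fix $0\le b\le d$. Consider the vertices $x$ that settle at level $j$ with red eligible and with $w^{\rm red}(S,x)=2^{b-d}$ at that moment. By (4), there are at most $L=\lfloor3d^2D^{z_j}2^{d-b}\rfloor$ of them. Assign the $i$th of $L$ gamblers to the $i$th such vertex when it settles. He predicts red on its next $(a-b)_+$ edges to $S$. Each prediction has conditional probability at most $1/2$, because the vertex never avoids blue.

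By Lemma 7 with $\rho=2^{-(a-b)_+}\le2^{b-a}$, at most
$$24d^2D^{z_j}2^{d-a}+n^3\le D^{z_j+1-s+o(1)}$$
gamblers win. Every vertex of $\Gamma\cap U_j$ has a winning gambler for some $b$. Summing over $b$ proves (d). ∎

### 4.3 There is no heavy triple

We apply Proposition 4 with $q=2^{-4/5}$, $\eta=1/16$ and $\gamma=\varepsilon/10$. Its size hypothesis holds because $|V|=2^{2d}\le2^{3n/4}=q^{-(1-\eta)n}$.

Assume the bounds of Lemma 9, and let $(t,S,W)$ satisfy (1). Then $|W|\le D$ and $|S|\le31n/32<8d/3$. Put
$$s=|S|/d,\qquad \kappa=\tfrac83-s>0,\qquad u=\min\{1,(2-s)_+\},$$
$$y_j=\min\Big\{1,\ (2-s\lambda_j)_+,\ \tfrac83\lambda_j-2+(1-s\lambda_j)_+\Big\}.$$
Since $2(z_j-z_{j-1})\le\varepsilon/4$, Lemma 9(a)–(c) and (3) give
$$|W\cap U|\le D^{u+o(1)},\qquad |W\cap B_j|\le D^{y_j+\varepsilon/4+o(1)}.\tag{6}$$

We need three elementary inequalities:
$$2y_j\le\lambda_j\kappa,\tag{7}$$
$$y_j+u\le\kappa,\tag{8}$$
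$$u+\min\{u,\ z_j+(1-s)_+\}\le\mu_j\kappa.\tag{9}$$

*Proof of (7).* If $s\lambda_j\le1$, the first and third terms in the definition of $y_j$ sum to $\lambda_j\kappa$. If $1\le s\lambda_j\le2$, the second and third terms do. If $s\lambda_j\ge2$, then $y_j=0$.

*Proof of (8).* If $s\ge2$, then $u=0$ and (7) suffices. If $s<2$, the third term in the definition of $y_j$ gives
$$y_j\le\max\{\tfrac83\lambda_j-2,\ \lambda_j\kappa-1\}\le\max\{\tfrac23,\ \kappa-1\}=\kappa-u.$$

*Proof of (9).* The case $s\ge2$ is trivial. Otherwise put $g=2-s$, so that $\kappa=g+\frac23$. Considering $s\le1$ and $s>1$ separately shows that the left side is at most $g+\min\{g,z_j\}$. If $g\le z_j$, then $2g/(g+\frac23)\le\mu_j$, as required. If $g\ge z_j$, then
$$g+z_j=(g-z_j)+\mu_j(z_j+\tfrac23)\le\mu_j\kappa.$$

We now bound $\sum_{e\in Q_t(W)}p_e^{\kappa d}$ by splitting the edges into a bounded number of classes.

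**Edges with one end in $B_i$ and the other in $B_j$, where $i\le j$.** These have $p_e\le2^{-\lambda_i}$. By (7) and $\lambda_j\le\lambda_i$, we have $y_i+y_j\le\lambda_i\kappa$. By (6), they contribute at most $D^{\varepsilon/2+o(1)}$.

**Edges between $U$ and $B_j$.** These have $p_e=1/2$. By (6) and (8), they contribute at most $D^{\varepsilon/4+o(1)}$.

**Edges inside $U$.** Such an edge has $p_e=2^{-\mu_j}$, where $j$ is the smaller of the levels of its ends when it was built. Fix $j$. By (6), there are at most $D^{2u+o(1)}$ such edges in $W$.

If $j<J$, consider an end that had level $j$ when the edge was built. Either it was unsettled at that moment, or it belongs to $U_j$. A vertex receives at most $\lceil D^{z_j}\rceil$ edges while it is unsettled at level $j$. By Lemma 9(d), the number of these edges is therefore at most
$$|W\cap U|\big(\lceil D^{z_j}\rceil+|W\cap U_j|\big)\le D^{u+z_j+(1-s)_++o(1)}.$$
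The final bound also holds for $j=J$, since $u\le1=z_J$. By (9), these edges contribute at most $D^{o(1)}$.

Altogether, $\sum_{e\in Q_t(W)}p_e^{\kappa d}\le D^{\varepsilon/2+o(1)}$. Since $n-|S|\ge(\kappa+\varepsilon)d$ and $p_e\le2^{-4/5}$,
$$\sum_{e\in Q_t(W)}p_e^{\,n-|S|}\le D^{\varepsilon/2-4\varepsilon/5+o(1)}\le2^{-\varepsilon n/10}.$$

Thus whp no triple is heavy. By Proposition 4, whp no red $K_n$ is created. The same holds for blue, which proves Theorem 1. ∎

## 5. Proof of Theorem 3

Let $G$ be a $K_m$-free graph on $R$ vertices with no independent set of size $n$. Put $R'=r(m-1,n)$ and $h=\lfloor R/(2R')\rfloor$. We may assume $h\ge1$. Every degree in $G$ is less than $R'$. Choosing an independent set greedily gives $R\le(n-1)R'$, so $h\le n-1$.

Painter labels some vertices of the game with distinct vertices of $G$. A new edge is coloured red if and only if both its ends already have labels and these labels are adjacent in $G$. After colouring the edge, Painter considers in turn each end whose degree has just reached $h$. That vertex receives an unused label which is *nonadjacent in $G$ to the labels of all its labelled neighbours*.

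Such a label exists throughout the first $\lfloor hR/4\rfloor$ moves. At most $R/2$ vertices reach degree $h$ in this time, so fewer than $R/2$ labels are already in use. The nonadjacency condition excludes at most $hR'\le R/2$ more.

An edge built before both its ends were labelled is blue, and if both ends are later labelled, their labels are nonadjacent. Hence any built edge between labelled vertices is red exactly when their labels are adjacent in $G$.

Every vertex of a red $K_m$ is labelled, by the colouring rule. Every vertex of a blue $K_n$ is labelled, since its degree is at least $n-1\ge h$. By the choice of $G$, neither clique can occur. This proves $\tilde r(m,n)\ge hR/4$.

For fixed $m\ge3$, Bradač [4, Theorem 1.1] proved that
$$r(m,n)=\Omega_m\big(n^{m-1}/(\log n)^{2m-4}\big),$$
and Ajtai, Komlós and Szemerédi [1] proved that
$$r(m-1,n)=O_m\big(n^{m-2}/(\log n)^{m-3}\big).$$
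Substituting gives $\tilde r(m,n)=\Omega_m\big(n^m/(\log n)^{3m-5}\big)$. The upper bound $\tilde r(m,n)=O_m(n^m)$ from [5, Theorem 5] completes the proof. ∎

The reduction uses only the values of the Ramsey numbers. Sharper logarithmic estimates for them, such as those announced in [14], can be substituted directly.
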